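\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bG}{\mathbb G}
\newcommand{\bW}{\mathbb W}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\Lp}{\mathcal L_p}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title[The Bernoulli problem in Carnot groups]{Regularity of the free boundary for the Bernoulli problem in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{S:intro}

The one-phase Bernoulli problem asks for a nonnegative function which is harmonic where it is positive, and whose gradient has unit length along the boundary of that set. Much of the modern theory of free boundaries has grown out of it. Alt and Caffarelli \cite{AC} proved that, for energy minimizers in $\R^n$, a flat free boundary is of class $C^{1,\alpha}$, hence smooth by \cite{KN}, and that almost every free boundary point is flat. Flatness was later shown to suffice for viscosity solutions as well, see \cite{C}, \cite{DS}, and the theorem of Alt and Caffarelli was extended to the $p$-Laplacian in \cite{DP}. For $p=2$ minimizers have no singular points when $n\le 4$, see \cite{W}, \cite{CJK}, \cite{JS}, whereas they can have them when $n=7$, see \cite{DJ}.

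The problem has a natural subelliptic counterpart. Let $\bG$ be a Carnot group of homogeneous dimension $Q$, let $X_1,\dots,X_m$, $m\ge2$, be an orthonormal basis of the first layer of its Lie algebra, and write $Xu=(X_1u,\dots,X_mu)$. For $1<p<\infty$ consider
\begin{equation}\label{J}
J(u,O)=\int_O|Xu|^p\,dg+(p-1)\,|\{u>0\}\cap O|.
\end{equation}
A nonnegative $u\in W^{1,p}_{H,loc}(D)$ is a \emph{minimizer} in the open set $D\subset\bG$ if $J(u,O)\le J(v,O)$ whenever $O\Subset D$ is open and $v-u$ has compact support in $O$. Minimizers are continuous, see Section \ref{S:min}. We set $\Om(u)=\{u>0\}$ and $F(u)=D\cap\p\Om(u)$. The Euler--Lagrange problem of \eqref{J} is
\begin{equation}\label{fbp}
\Lp u\overset{def}{=}\sum_{i=1}^mX_i(|Xu|^{p-2}X_iu)=0\ \ \text{in }\Om(u),\qquad |Xu|=1\ \ \text{on }F(u).
\end{equation}

Earlier work on \eqref{fbp} has centered on the growth and regularity of the function $u$. For $p=2$, Ferrari and Valdinoci \cite{FV} obtained linear growth and density estimates in the Heisenberg group $\mathbb H^n$. Dzhugan and Ferrari \cite{DF} derived the free boundary condition by domain variations, and Ferrari, Forcillo and Merlino \cite{FFM} proved the Lipschitz continuity of almost minimizers in groups of step two. For the obstacle problem in step two, a regularity theorem for the free boundary is due to Danielli, Garofalo and Petrosyan \cite{DGP}. For the Bernoulli problem we know of no such theorem in any non-Abelian group, even for $\bG=\mathbb H^1$ and $p=2$.

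Several classical tools are missing here. The derivatives $X_iu$ do not solve the linearized equation, and a Neumann problem cannot be reduced to an interior one by reflection. The hodograph transform produces vector fields whose coefficients depend on the unknown function. Monotonicity formulas can fail, see \cite{FF}. Finally, a smooth hypersurface may have \emph{characteristic points}, at which all the $X_i$ are tangent to it. At such a point no smooth function vanishing on the hypersurface satisfies $|Xu|=1$.

In this paper we prove the theorem of Alt and Caffarelli, with $C^\infty$ regularity, in every Carnot group and for every $1<p<\infty$. We call $g\in F(u)$ \emph{regular} if $u=U^+$ near $g$, for a $C^\infty$ function $U$ with $|XU|=1$ on $\{U=0\}$. Near such a point $F(u)$ is a non-characteristic hypersurface, smooth in the Euclidean sense, and \eqref{fbp} holds classically. The remaining points of $F(u)$ form the relatively closed \emph{singular set} $\Sigma(u)$. For a unit vector $\nu\in\R^m$ we let $\ell_\nu=\langle x,\nu\rangle$, where $x=(x_1,\dots,x_m)$ are the coordinates of the first layer. Balls, Hausdorff measures and dimensions refer to the Carnot--Carath\'eodory distance. Viscosity solutions are introduced in Definition \ref{D:visc}.

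\begin{thrm}[Flat free boundaries are smooth]\label{T:flat}
There exists $\ep_0=\ep_0(\bG,p)>0$ with the following property. If $u$ is a viscosity solution of \eqref{fbp} in $B_1$, and for some unit vector $\nu$
\[
(\ell_\nu-\ep_0)^+\le u\le(\ell_\nu+\ep_0)^+\quad\text{in }B_1,
\]
then every point of $F(u)\cap B_{1/2}$ is regular.
\end{thrm}

For minimizers no flatness needs to be assumed.

\begin{thrm}\label{T:min}
Let $u$ be a minimizer in $D\subset\bG$. Then $u$ is a viscosity solution of \eqref{fbp}, and the following hold.
\begin{itemize}
\item[(i)] $\mathcal H^{Q-1}(F(u)\cap B(g,r))$ is comparable to $r^{Q-1}$ for every $g\in F(u)$ and all small $r$.
\item[(ii)] There exists $\vartheta=\vartheta(\bG,p)>0$ such that $\dim\Sigma(u)\le Q-1-\vartheta$. In particular, $\mathcal H^{Q-1}(\Sigma(u))=0$.
\item[(iii)] If $g\in F(u)$ and, for some $r_j\to0$, the dilated sets $\delta_{1/r_j}(g^{-1}\Om(u))$ converge in $L^1_{loc}$ to a half-space $\{\ell_\nu>0\}$, then $g$ is regular.
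\end{itemize}
\end{thrm}

The group $\mathbb H^1$ has topological dimension three and homogeneous dimension four, so the Euclidean results might suggest that its minimizers have no singular points. This is not so.

\begin{thrm}\label{T:sing}
In every non-Abelian Carnot group, and for every $1<p<\infty$, there is a minimizer with $\Sigma(u)\neq\varnothing$.
\end{thrm}

\begin{rmrk}
A minimizer in an open subset of $\mathbb H^1$, extended so as to be constant in the new variables, is a minimizer in $\mathbb H^1\times\R^n$, as one sees by slicing. In these groups the singular set can thus have dimension at least $Q-4$. We do not determine the best value of $\vartheta$.
\end{rmrk}

Our starting point is the work of Garofalo and Phuc \cite{GP}, who showed that positive $p$-harmonic functions in $\mathbb H^n$ vanish exactly linearly at the non-characteristic points of a $C^{1,1}$ boundary. Their idea is to use the Harnack inequality at the center of a tangent ball, and to carry the resulting bound to the boundary with an explicit barrier, which grows linearly along a non-characteristic segment or quasi-segment. We apply this mechanism to the difference between $u$ and an approximate solution of \eqref{fbp}, see Lemma \ref{L:harnack}. A general group has no explicit fundamental solution, so their gauge rings are replaced by thin paraboloids around a horizontal segment. Balls tangent at non-characteristic points enter a second time in Theorem \ref{T:min}, where they produce flat points without any appeal to rectifiability.

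The compactness scheme in Section \ref{S:bar} is that of De Silva \cite{DS}, which has its roots in \cite{S}. Polynomial approximation was used for the higher regularity of Euclidean free boundaries in \cite{DFS} and \cite{LZ}, and compactness was used at fixed non-characteristic boundaries in \cite{BGM}. Here we run the iteration on the manifold of formal solutions of \eqref{fbp} of a given order. This yields all derivatives without differentiating the equation, and it requires no gradient estimate for $p$-harmonic functions.

\section{Preliminaries}\label{S:prel}

A Carnot group of step $\kappa$ is a connected, simply connected Lie group $\bG$ with Lie algebra $V_1\oplus\dots\oplus V_\kappa$, where $[V_1,V_j]=V_{j+1}$ and $V_{\kappa+1}=\{0\}$. We refer to \cite{BLU} for the basic facts. Exponential coordinates adapted to the layers identify $\bG$ with $\R^N$, the identity $e$ with the origin, and Haar measure with Lebesgue measure. The dilation $\delta_r$ acts on $V_j$ as multiplication by $r^j$, and $Q=\sum j\dim V_j$. The Carnot--Carath\'eodory distance $d$ is geodesic, left-invariant and homogeneous, and on bounded sets
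\begin{equation}\label{dist}
c|g-g'|\le d(g,g')\le C|g-g'|^{1/\kappa}.
\end{equation}
We write $B(g,r)$ for its open balls, $B_r=B(e,r)$, $d(g)=d(g,e)$, and
\[
u_{g,r}(h)=r^{-1}u(g\,\delta_rh).
\]
We call $u_{g,r}$ a \emph{rescaling} of $u$. Constants may always depend on $\bG$ and $p$.

The space $W^{1,p}_H(D)$ consists of the $f\in L^p(D)$ with $Xf\in L^p(D)$. By a cut-off between concentric balls of radii $\rho<\rho'$ we mean a Lipschitz function $0\le\zeta\le1$, equal to one on the first and compactly supported in the second, with $|X\zeta|\le2/(\rho'-\rho)$. We will use the Sobolev and Poincar\'e inequalities
\begin{equation}\label{sob}
\|f\|_{L^{Q/(Q-1)}}\le C\|Xf\|_{L^1},\qquad \int_{B_r}|f-f_{B_r}|\le Cr\int_{B_r}|Xf|,
\end{equation}
the first for compactly supported $f$, see \cite{J}, \cite{GN}.

A coordinate of $V_j$ is assigned degree $j$. We let $\cP_k$ be the space of polynomials of degree at most $k$ in this sense, with $\cP_{-1}=\{0\}$, and we let $\|P\|$ be the sum of the absolute values of the coefficients of $P$. Left translations preserve $\cP_k$. If $f$ is smooth, $T_kf\in\cP_k$ denotes the part of degree at most $k$ of its Taylor series at $e$. Then $X_iT_k=T_{k-1}X_i$, and on any Euclidean ball or half-ball centered at $e$
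\begin{equation}\label{taylor}
|f(g)-T_kf(g)|\le C\|f\|_{C^{k+1}}\,d(g)^{k+1}.
\end{equation}

The function $\ell_\nu$ is a homomorphism with $X\ell_\nu=\nu$. Since \eqref{J} and \eqref{fbp} do not depend on the orthonormal basis of $V_1$, for a given $\nu$ we can assume that $\nu=e_1$. Let $\bW$ be the subgroup $\{x_1=0\}$. Every point is uniquely of the form
\[
g=w\exp(sX_1),\qquad w\in\bW,\quad s=x_1(g).
\]
This change of variables preserves the spaces $\cP_k$, and
\[
X_1=\p_s,\qquad X_js=0\ \ (j\ge2),\qquad dg=dw\,ds.
\]
Moreover $d(g,\bW)=d(g,w)=|s|$. The curves $s\mapsto w\exp(sX_1)$ are the analogues of the non-characteristic segments of \cite{GP}. We write $|w|$ for the Euclidean norm of $w$, and we set $\bG^+=\{s>0\}$ and $B_r^+=B_r\cap\bG^+$.

The linearization of $\Lp$ at $x_1$ is the sub-Laplacian
\[
L=(p-1)X_1^2+X_2^2+\dots+X_m^2,
\]
which is hypoelliptic by \cite{H}. Our barriers come from the following observation. If $\psi=s\pm\Lambda|w|^2$, then $X_1\psi=1$. Therefore, on any given compact set and for $M$ large,
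\begin{equation}\label{barrier}
X_1e^{M\psi}>0,\qquad Le^{M\psi}\ge Me^{M\psi}\big((p-1)M+L\psi\big)>0.
\end{equation}

\section{$p$-Harmonic functions}\label{S:pharm}

Let $A(\xi)=|\xi|^{p-2}\xi$. A function $u\in W^{1,p}_{H,loc}(D)$ is $p$-harmonic if $\int\langle A(Xu),X\phi\rangle=0$ for all $\phi\in C_0^\infty(D)$. Such functions are continuous, and the nonnegative ones satisfy the Harnack inequality, see \cite{CDG}. The monotonicity of $A$ gives the weak comparison principle.

Suppose that $\phi$ is smooth, $X\phi(g)\ne0$, and $u-\phi$ has a local minimum, equal to zero, at $g$. Then $\Lp\phi(g)\le0$. Otherwise, on a small Euclidean ball around $g$ and for small $\tau>0$, the function $\phi-|\cdot-g|^4+\tau$ would be a subsolution lying below $u$ on the boundary and above $u$ at $g$. The reverse inequality holds at a local maximum.

\begin{dfn}\label{D:visc}
A nonnegative $u\in C(D)$ is a \emph{viscosity solution} of \eqref{fbp} if it is $p$-harmonic in $\Om(u)$ and the following holds. Let $g\in F(u)$, and let $\phi$ be smooth near $g$ with $\phi(g)=0$ and $X\phi(g)\ne0$. If $\phi\le u$ near $g$, then $|X\phi(g)|\le1$. If $u\le\phi^+$ near $g$, then $|X\phi(g)|\ge1$.
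\end{dfn}

Rescalings preserve both viscosity solutions and minimizers. Since the difference of two $p$-harmonic functions is not $p$-harmonic, we need a substitute for the Harnack inequality. We obtain it from the following form of De Giorgi's lemma.

\begin{lemma}\label{L:dg}
Given $a>1$ and $b,K,\sigma>0$, there is $\lambda_0\in(0,1)$ with the following property. Let $0\le f\in W^{1,a}_{H,loc}(B_2)$ satisfy $|\{f\ge1\}\cap B_1|\ge\sigma$ and
\begin{equation}\label{dg}
\int_{\{f<\lambda\}\cap B_\rho}|Xf|^a\le\frac{K\lambda^a}{(\rho'-\rho)^b}\,|\{f<\lambda\}\cap B_{\rho'}|
\end{equation}
for $\lambda_0\le\lambda\le1$ and $1\le\rho<\rho'<2$. Then $f\ge\lambda_0$ a.e. in $B_1$.
\end{lemma}

\begin{proof}
Let $\lambda_0=2^{-n-1}$, with $n$ to be chosen, and $E_j=\{f<2^{-j}\}\cap B_{3/2}$. The function $\min\{(2^{-j}-f)^+,2^{-j-1}\}$ vanishes on a subset of $B_1$ of measure at least $\sigma$. For $j<n$ the Poincar\'e inequality and \eqref{dg} give
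\[
2^{-j-1}|E_{j+1}|\le C\int_{E_j\setminus E_{j+1}}|Xf|\le C2^{-j}|E_j\setminus E_{j+1}|^{1-1/a}.
\]
Hence $|E_n|^{a/(a-1)}\le C|E_j\setminus E_{j+1}|$, and summing over $j$ we find $|E_n|^{a/(a-1)}\le C/n$.

Now let $l_i=\lambda_0(1+2^{-i})$, $\rho_i=1+2^{-i-1}$ and $Y_i=|\{f<l_i\}\cap B_{\rho_i}|$. Apply the Sobolev inequality to $\zeta(l_i-f)^+$, where $\zeta$ is a cut-off between the radii $\rho_{i+1}$ and $(\rho_i+\rho_{i+1})/2$. By H\"older's inequality and \eqref{dg},
\[
(l_i-l_{i+1})Y_{i+1}^{(Q-1)/Q}\le C^{i+1}l_iY_i.
\]
Thus $Y_{i+1}\le C^{i+1}Y_i^{Q/(Q-1)}$, with $C$ independent of $n$. For $n$ large $Y_0=|E_n|$ is so small that $Y_i\to0$.
\end{proof}

\begin{lemma}\label{L:int}
Given $\sigma>0$, there is $\lambda_0\in(0,1)$ with the following property. Let $u$ be $p$-harmonic in $B_2$, let $0<\ep\le1$, and let $P$ be smooth, with $\frac12\le|XP|\le2$ and $|\Lp P|\le\lambda_0\ep$. Suppose that, for one choice of the sign, $f=\pm(u-P)/\ep$ is nonnegative in $B_2$ and $|\{f\ge1\}\cap B_1|\ge\sigma$. Then $f\ge\lambda_0$ in $B_1$.
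\end{lemma}

\begin{proof}
We verify \eqref{dg} with $a=\min\{p,2\}$, $b=\max\{p,2\}$ and $K=K(p)$. Put $t=|Xu-XP|$, $G=(1+t)^{p-2}t^2$ and $\tau=\ep\lambda\le1$. Since $|XP|$ is comparable to one,
\[
\langle A(Xu)-A(XP),Xu-XP\rangle\ge cG,\qquad|A(Xu)-A(XP)|\le C(1+t)^{p-2}t.
\]
Let $\zeta$ be a cut-off between $B_\rho$ and $B_{\rho'}$, and let $E=\{f<\lambda\}\cap B_{\rho'}$. We test the difference of the equations of $u$ and $P$ with $\ep\zeta^b(\lambda-f)^+$. As $|\Lp P|\le\tau$, this gives
\[
\int_EG\zeta^b\le C_0\tau\int_E(1+t)^{p-2}t\,\zeta^{b-1}|X\zeta|+C\tau^2|E|.
\]
The part of the integral on the right where $t\zeta\ge2C_0\tau|X\zeta|$ is absorbed by the left-hand side. Elsewhere
\[
(1+t)^{p-2}t\,\zeta^{b-1}\le(1+t\zeta)^{b-2}t\zeta\le C\tau(1+|X\zeta|)^{b-1}.
\]
Hence $\int_EG\zeta^b\le C\tau^2(\rho'-\rho)^{-b}|E|$. Finally, $|Xf|/\lambda=t/\tau$ and $(t/\tau)^a\le1+CG/\tau^2$. For $p<2$ the last inequality follows from the fact that $1+t\le2t/\tau$ when $t\ge\tau$.
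\end{proof}

Since $\sigma$ and $\ep$ can be taken arbitrarily small, the lemma contains a strong comparison principle. If $u$ is $p$-harmonic near $g$, $\alpha>0$, and $u-\alpha\ell_\nu$ has one sign near $g$ and vanishes at $g$, then it vanishes in a neighborhood of $g$.

\section{The Neumann problem in a vertical half-space}\label{S:neu}

The linearization of \eqref{fbp} at $x_1^+$ is
\begin{equation}\label{neu}
Lv=0\ \ \text{in }\bG^+,\qquad X_1v=0\ \ \text{on }\bW.
\end{equation}
Its regularity theory is in the spirit of Kohn and Nirenberg \cite{KoN}. We give a direct proof of what we need. Let
\[
\mathcal E(v,\phi)=\int_{\bG^+}\Big((p-1)X_1vX_1\phi+\sum_{j\ge2}X_jvX_j\phi\Big)dg.
\]
We call $v\in W^{1,2}_H(B_r^+)$ a \emph{weak solution} in $B_r^+$ if $\mathcal E(v,\phi)=0$ for all $\phi\in W^{1,2}_H(\bG^+)$ which vanish outside a compact subset of $B_r$. Restrictions of functions in $C_0^\infty(\bG)$ are dense in $W^{1,2}_H(\bG^+)$. To see this one cuts off, translates on the left by $\exp(tX_1)$, and mollifies by averaging left translates. The last two operations commute with the $X_j$. This justifies the integrations by parts below.

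\begin{lemma}\label{L:neu}
A weak solution $v$ in $B_1^+$ is $C^\infty$ in $B_1\cap\{s\ge0\}$ and satisfies \eqref{neu} there. On each compact subset of this set, and for each $k$, one has $\|v\|_{C^k}\le C\|v\|_{L^2(B_1^+)}$, with $C$ independent of $v$.
\end{lemma}

\begin{proof}
Assume $\|v\|_{L^2(B_1^+)}=1$. Fix a smooth $\omega\ge0$ with integral one, supported in $B(\exp(2X_1),1)$, and define
\[
M_rf(g)=\int f(g\,\delta_rh)\,\omega(h)\,dh.
\]
If $\omega(h)\neq0$, then $e$ is joined to $\delta_rh$ by a horizontal curve in $\{s\ge0\}$ of length at most $3r$. Integrating along this curve, and using the right invariance of the measure, we obtain
\begin{equation}\label{moll}
\|f-M_rf\|_{L^2(B_\rho^+)}\le3r\|Xf\|_{L^2(B^+_{\rho+3r})}.
\end{equation}

Let $Z$ belong to the Lie algebra of $\bW$, and put $f(g)=v(\exp(tZ)g)-v(g)$. For small $t$ this is a weak solution in $B_{3/4}^+$. Let $\frac12\le\rho<\rho'\le\frac34$ and $r=c(\rho'-\rho)$. By Caccioppoli's inequality, obtained by testing with $\zeta^2f$, the right-hand side of \eqref{moll} is at most $\frac12\|f\|_{L^2(B^+_{\rho'})}$ if $c$ is small. On the other hand, $M_r$ commutes with left translations, and differentiating its kernel shows that the Euclidean gradient of $M_rv$ is at most $Cr^{-Q-\kappa}$. Therefore
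\[
\|f\|_{L^2(B_\rho^+)}\le\tfrac12\|f\|_{L^2(B_{\rho'}^+)}+C|t|(\rho'-\rho)^{-Q-\kappa}.
\]
The usual iteration over radii, \cite[Lemma 6.1]{Gi}, gives $\|f\|_{L^2(B_{1/2}^+)}\le C|t|$. We use Caccioppoli's inequality once more and let $t\to0$. It follows that the right-invariant derivative of $v$ along $Z$ is a weak solution in $B^+_{1/4}$, with norm at most $C$.

The argument can be repeated any number of times. These right-invariant fields commute with $\p_s$ and span the tangent spaces of the level sets of $s$. Hence, for every $k$, the $w$-derivatives of $v$ and $\p_sv$ up to order $k$ are bounded in $L^2$ on a half-ball centered at $e$. Since $X_2,\dots,X_m$ involve only $w$-derivatives, the equation $(p-1)\p_s^2v=-\sum_{j\ge2}X_j^2v$ bounds the remaining derivatives by induction. The Euclidean Sobolev embedding now gives the $C^k$ estimate near $e$. By translation and dilation it holds near every point of $\bW\cap B_1$, and in the interior it follows from hypoellipticity. An integration by parts gives $X_1v=0$ on $\bW$.
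\end{proof}

Fix $\Lambda$ so large that the set
\[
\cO=\{s\ge0,\ s+\Lambda|w|^2<1/8\}
\]
has closure in $B_{1/4}$. Note that $\cO$ contains its flat face. We call $v\in C(\overline\cO)$ a \emph{viscosity solution} of \eqref{neu} if both $v$ and $-v$ have the following property. Whenever $h$ is smooth and $v-h$ has a local minimum relative to $\cO$ at $g\in\cO$, either $Lh(g)\le0$, or $g\in\bW$ and $X_1h(g)\le0$.

\begin{prop}\label{P:neu}
For every $k\ge1$ there is $K$ such that, if $v$ is a viscosity solution of \eqref{neu} with $|v|\le1$, then some $q\in\cP_k$ solves \eqref{neu} and satisfies
\[
\|q\|\le K,\qquad|v(g)-q(g)|\le Kd(g)^{k+1}\quad\text{in }\cO.
\]
\end{prop}

\begin{proof}
Let $\beta=e^{M/8}-e^{M(s+\Lambda|w|^2)}$. This function is positive in $\cO$ and vanishes on $\overline\cO\setminus\cO$. By \eqref{barrier}, $L\beta<0$ and $X_1\beta<0$ on $\overline\cO$ for $M$ large.

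Let $\mathcal V$ be the space of the $\phi\in W^{1,2}_H(\bG^+)$ which vanish a.e. outside $\cO$. Integration in $s$ shows that $\mathcal E$ is coercive on $\mathcal V$. Given $f\in C_0^\infty(\bG)$, there is thus $\tilde v\in f+\mathcal V$ with $\mathcal E(\tilde v,\phi)=0$ for all $\phi\in\mathcal V$. By Lemma \ref{L:neu} and hypoellipticity, $\tilde v$ is a smooth solution of \eqref{neu} in $\cO$.

For $C_f$ large, $\psi=f+C_f\beta$ satisfies $L\psi\le0$ and $X_1\psi\le0$ on $\overline\cO$. Consequently, for $0\le\phi\in\mathcal V$,
\[
\mathcal E(\psi,\phi)=-\int_{\bG^+}\phi L\psi-(p-1)\int_\bW\phi X_1\psi\,dw\ge0.
\]
The choice $\phi=(\tilde v-f-C_f\beta^+)^+$ gives $\tilde v\le\psi$ in $\cO$. Arguing in the same way from below, we find $|\tilde v-f|\le C_f\beta$. Thus $\tilde v$ is continuous on $\overline\cO$ and equals $f$ on $\overline\cO\setminus\cO$.

For $\tau>0$ the function $h=\tilde v-\tau\beta$ has $Lh>0$ in $\cO$ and $X_1h>0$ on $\cO\cap\bW$, and locally it extends smoothly across $\bW$. The minimum of $v-h$ is therefore attained on $\overline\cO\setminus\cO$. Letting $\tau\to0$, and treating $-v$ in the same way, we get $\sup_\cO|v-\tilde v|\le\sup_\cO|v-f|$.

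Hence $v$ is a uniform limit of smooth solutions. By Lemma \ref{L:neu} it is itself a smooth solution on a fixed half-ball centered at $e$, with universal bounds on its derivatives. We take $q=T_kv$. This polynomial solves \eqref{neu} because $X_iT_k=T_{k-1}X_i$. The estimate follows from \eqref{taylor} near $e$, and from $|v|\le1$ elsewhere.
\end{proof}

\section{Barriers along non-characteristic segments}\label{S:bar}

We say that $u$ is \emph{$\ep$-close to $P$} in a set if
\[
(P-\ep)^+\le u\le(P+\ep)^+
\]
there. In an open set this means that $v=(u-P)/\ep$ satisfies $v\ge-1$ everywhere and $v\le1$ on $\overline{\Om(u)}$. It implies that $|P|\le\ep$ on $F(u)$.

\begin{dfn}\label{D:adm}
Let $0<\ep\le\eta$. A pair $(u,P)$ is \emph{$(\ep,\eta)$-flat} if $u$ is a viscosity solution of \eqref{fbp} in $B_1$, $P$ is smooth, $u$ is $\ep$-close to $P$ in $B_1$, and in this ball
\begin{gather*}
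|XP-e_1|\le\eta,\qquad|X_iX_jP|\le\eta,\\
|\Lp P|\le\eta\ep,\qquad\big||XP|^2-1\big|\le\eta(\ep+|P|).
\end{gather*}
\end{dfn}

The number $\ep$ may be far smaller than the distance of $P$ from the linear functions. This freedom is what will give regularity of every order.

\begin{lemma}\label{L:touch}
Let $(u,P)$ be $(\ep,\eta)$-flat, $v=(u-P)/\ep$, and let $h$ be smooth near $g\in B_1$. There is $C$, depending only on a bound for $Xh(g)$ and $X_iX_jh(g)$, such that the following holds if $\eta\le1/C$. If $v-h$ has a local minimum at $g$, then
\[
g\in\Om(u)\ \text{ and }\ Lh(g)\le C\eta,\qquad\text{or}\qquad g\in F(u)\ \text{ and }\ X_1h(g)\le C\eta.
\]
The same conclusion holds if $g\in\overline{\Om(u)}$ and the restriction of $-v-h$ to $\overline{\Om(u)}$ has a local minimum at $g$.
\end{lemma}

\begin{proof}
In the first case $\phi=P+\ep h+\text{const}$ touches $u$ from below at $g$. Since $X\phi(g)\ne0$, the function $u$ cannot vanish identically near $g$, and so $g\in\overline{\Om(u)}$. Writing $\Lp\phi=\sum\p_jA_i(X\phi)X_iX_j\phi$, we find at $g$
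\[
\Lp\phi=\Lp P+\ep Lh+O(\ep\eta)=\ep\big(Lh+O(\eta)\big).
\]
If $g\in\Om(u)$, this is nonpositive by Section \ref{S:pharm}. If $g\in F(u)$, then $|P(g)|\le\ep$, and Definition \ref{D:visc} gives
\[
1\ge|X\phi(g)|^2=1+\ep\big(2X_1h(g)+O(\eta)\big).
\]
In the second case $\phi=P-\ep h+\text{const}$ satisfies $\phi(g)=u(g)$ and $u\le\phi^+$ near $g$. The same computations apply, with $-h$ in place of $h$ and the inequalities reversed.
\end{proof}

The next lemma is the counterpart, for $u-P$, of the estimate from below in \cite{GP}.

\begin{lemma}\label{L:harnack}
There exist $\eta_0,\rho_0,\theta\in(0,\frac1{32})$ such that, if $(u,P)$ is $(\ep,\eta_0)$-flat, then in $B_{\rho_0}$ the function $u$ is $(1-\theta)\ep$-close either to $P+\theta\ep$ or to $P-\theta\ep$.
\end{lemma}

\begin{proof}
Integrating along geodesics we have $|P-P(e)-x_1|\le\eta_0$ in $B_1$. If $P(e)<-\frac18$, then $P+\ep<0$ in $B_{\rho_0}$ and there is nothing to prove. Assume that $P(e)\ge-\frac18$, and let $g_1=\exp(\frac12X_1)$. In $B(g_1,\frac18)$ we have $P>\ep$, so that $u$ is positive and $p$-harmonic there.

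Let $v=(u-P)/\ep$. One of the sets $\{v\ge0\}$, $\{v\le0\}$ fills at least half of $B'=B(g_1,\frac1{16})$. If $\eta_0$ is small, Lemma \ref{L:int} applies after rescaling to $u$ and $P-\ep$, or to $u$ and $P+\ep$. It yields
\begin{equation}\label{alt}
v\ge-1+\lambda_0\ \text{ in }B',\qquad\text{or}\qquad-v\ge-1+\lambda_0\ \text{ in }B'.
\end{equation}

We now carry this gain along the segment from $g_1$ to $e$. Let
\[
\cT=\{\Lambda'|w|^2-\tfrac14<s<\tfrac12\},\qquad h=c\big(e^{M(s+\frac14-\Lambda'|w|^2)}-1\big).
\]
We choose $\Lambda'$ so large that $\overline\cT\subset B_1$ and the face $\overline\cT\cap\{s=\frac12\}$ lies in $B'$. By \eqref{barrier} we can choose $M$ so that $Lh$ and $X_1h$ are positive on $\overline\cT$, and then $c>0$ so that $h\le\lambda_0$ there. Note that $h=0$ on the lateral boundary of $\cT$.

In the first case of \eqref{alt} we have $v-h\ge-1$ on $\p\cT$. If $\eta_0$ is small, Lemma \ref{L:touch} shows that $v-h$ has no local minimum in $\cT$. Hence $v\ge-1+h$ in $\cT$. In the second case we minimize $-v-h$ over $\overline\cT\cap\overline{\Om(u)}$, and obtain $v\le1-h$ on this set. Since $e\in\cT$, we can fix $\rho_0$ and $\theta$ such that $B_{\rho_0}\subset\cT$ and $h\ge2\theta$ in $B_{\rho_0}$. The conclusion follows.
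\end{proof}

\begin{prop}\label{P:improve}
For every $k\ge1$ there are $K$ and $\rho,\eta\in(0,1)$ with the following property. Let $(u,P)$ be $(\ep,\eta)$-flat, with $e\in F(u)$ and $P(e)=0$. Then there is a solution $q\in\cP_k$ of \eqref{neu}, with $q(e)=0$ and $\|q\|\le K$, such that $u$ is $\frac12\ep\rho^{k+1/2}$-close to $P+\ep q$ in $B_\rho$.
\end{prop}

\begin{proof}
Take $K$ from Proposition \ref{P:neu}, and fix $\rho<\frac14$ with $K\rho^{1/2}\le\frac14$ and $\overline{B}_\rho\cap\{s\ge0\}\subset\cO$. Suppose that the conclusion fails for $(\ep_j,\eta_j)$-flat pairs $(u_j,P_j)$ with $\eta_j\to0$. Put $v_j=(u_j-P_j)/\ep_j$ and $\Om_j=\Om(u_j)$.

Fix $g\in B_{1/2}$ and let $r_n=\rho_0^n/2$. Suppose that in $B(g,r_n)$ the function $u_j$ is $(1-\theta)^n\ep_j$-close to $P_j+c$, where $|c|\le(1-(1-\theta)^n)\ep_j$. This is true for $n=0$. The number $\ep'=(1-\theta)^n\ep_j/r_n$ is at least $2\ep_j$. Hence the rescalings of $u_j$ and $P_j+c$, with center $g$ and radius $r_n$, form an $(\ep',\eta_0)$-flat pair as long as $\ep'\le\eta_0$ and $\eta_j\le\eta_0$. Lemma \ref{L:harnack} then gives the same assertion for $n+1$. We infer that there are $C,\gamma>0$ such that, for $0<r<\frac12$ and all $j\ge j(r)$,
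\begin{equation}\label{osc}
\sup_{B(g,r)\cap\overline{\Om}_j}v_j-\inf_{B(g,r)}v_j\le Cr^\gamma,\qquad g\in B_{1/2}.
\end{equation}

Since $|P_j-x_1|\le\eta_j$, each compact subset of $B_{1/2}^+$ eventually lies in $\Om_j$, where $|v_j|\le1$. By \eqref{osc} a subsequence converges pointwise in $B^+_{1/2}$ to a H\"older continuous function $v$ with $|v|\le1$, which we extend to the closure. Let $g_j\to g\in B_{1/2}$. If $s(g)\ge0$, then \eqref{osc} gives
\begin{equation}\label{limits}
\liminf v_j(g_j)\ge v(g),\qquad\text{and}\qquad v_j(g_j)\to v(g)\ \text{ if }g_j\in\overline\Om_j.
\end{equation}
If $s(g)<0$, then $g_j\notin\overline\Om_j$ for large $j$, and $v_j(g_j)\to+\infty$.

We claim that $v$ is a viscosity solution of \eqref{neu}. Let $v-h$ have a local minimum at $g\in\cO$. Subtracting $|\cdot-g|^4$ from $h$, we may assume that it is strict. By the limits just described, the points $g_j$ at which $v_j-h$ attains its minimum over a small closed ball around $g$ converge to $g$. We apply Lemma \ref{L:touch} at $g_j$ and observe that $|s|\le2\eta_j$ on $F(u_j)$. In the limit, either $Lh(g)\le0$, or $g\in\bW$ and $X_1h(g)\le0$. For $-v$ we minimize $-v_j-h$ over the part of the ball in $\overline\Om_j$. This proves the claim.

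Let $q$ be given by Proposition \ref{P:neu}. Since $e\in\overline\Om_j$ and $v_j(e)=0$, we have $q(e)=v(e)=0$. Also $|v-q|\le\frac14\rho^{k+1/2}$ in $\overline B_\rho\cap\{s\ge0\}$. By \eqref{limits}, the sentence following it, and compactness, for large $j$
\[
v_j\ge q-\tfrac12\rho^{k+1/2}\ \text{ in }\overline B_\rho,\qquad v_j\le q+\tfrac12\rho^{k+1/2}\ \text{ in }\overline B_\rho\cap\overline\Om_j.
\]
This is the conclusion that was supposed to fail.
\end{proof}

\section{Proof of Theorem \ref{T:flat}}\label{S:flat}

To iterate Proposition \ref{P:improve} we must correct $P+\ep q$, so that it solves \eqref{fbp} to high order at $e$. Fix $k\ge1$. On the finite dimensional space of pairs $z=(P,R)\in\cP_k\times\cP_{k-2}$ with $P(e)=0$ we use the norm $\|P\|+\|R\|$. When $XP(e)\ne0$ we define
\[
\Phi(z)=\Big(T_{k-2}\Lp P,\ T_{k-1}\big(|XP|^2-1-RP\big)\Big)\in\cP_{k-2}\times\cP_{k-1}.
\]
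We call $z$ a \emph{formal solution} if $\Phi(z)=0$. The pair $z_0=(x_1,0)$ is one. The scaling
\[
z^r=(r^{-1}P\circ\delta_r,\ rR\circ\delta_r)
\]
preserves formal solutions and fixes $z_0$. It multiplies each coefficient by one of the numbers $1,r,\dots,r^{k-1}$.

\begin{lemma}\label{L:formal}
If $\tau=\|z-z_0\|$ is small, then there is a formal solution within distance $C\|\Phi(z)\|$ of $z$. If $z$ is itself a formal solution, then in $B_1$
\begin{equation}\label{resid}
|\Lp P|\le C\tau^2d(\cdot)^{k-1},\qquad\big||XP|^2-1-RP\big|\le C\tau^2d(\cdot)^k.
\end{equation}
\end{lemma}

\begin{proof}
Near $z_0$ the map $\mathcal N(z)=(\Lp P,|XP|^2-1-RP)$ is smooth, with values in the $C^k$ functions on a closed Euclidean ball containing $B_1$. Its differential at $z_0$ is
\begin{equation}\label{diff}
(q,S)\mapsto(Lq,\ 2X_1q-Sx_1).
\end{equation}
This takes values in $\cP_{k-2}\times\cP_{k-1}$, so it is also the differential of $\Phi$. Moreover, $\mathcal N(z)$ differs from an element of $\cP_{k-2}\times\cP_{k-1}$ by $O(\tau^2)$ in $C^k$. If $\Phi(z)=0$, \eqref{resid} therefore follows from \eqref{taylor}.

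The first assertion follows from the implicit function theorem once we know that \eqref{diff} is onto. Let $(f_1,f_2)\in\cP_{k-2}\times\cP_{k-1}$. Denote by $I$ the operator of integrating twice in $s$ from $s=0$, and let $L'=\sum_{j\ge2}X_j^2$. Since $L'$ commutes with multiplication by $s$, the operator $IL'$ on $\cP_k$ raises the order of vanishing on $\bW$ by at least two, and so it is nilpotent. Hence the equation
\[
q=\tfrac12sf_2(w,0)+\tfrac1{p-1}I(f_1-L'q)
\]
has a solution $q\in\cP_k$. It satisfies $q(e)=0$ and $Lq=f_1$. Also $2X_1q-f_2$ vanishes on $\bW$, and so it equals $Sx_1$ with $S\in\cP_{k-2}$.
\end{proof}

\begin{prop}\label{P:expand}
For every $k\ge1$ there are $\ep_k,C_k>0$ such that the following hold for every unit vector $\nu$.
\begin{itemize}
\item[(i)] Let $u$ be a viscosity solution in $B_1$ which is $\ep_k$-close to $\ell_\nu$, and let $e\in F(u)$. Then there is $P\in\cP_k$, with $\|P\|\le C_k$, $P(e)=0$ and $|XP(e)|=1$, such that $u$ is $C_kr^{k+1/2}$-close to $P$ in $B_r$ for $0<r\le1$.
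\item[(ii)] Let $u$ be $p$-harmonic in $B_1$, with $|u-u(e)-\ell_\nu|\le\ep_k$. Then there is $P\in\cP_k$, with $\|P\|\le C_k$ and $\frac12\le|XP(e)|\le2$, such that $|u-u(e)-P|\le C_kd(\cdot)^{k+1/2}$ in $B_1$.
\end{itemize}
\end{prop}

\begin{proof}
Since $|\ell_\nu-\ell_{\nu'}|\le|\nu-\nu'|$ in $B_1$ and the unit sphere is compact, it suffices to treat one $\nu$ at a time. We take $\nu=e_1$.

(i) Let $K,\rho,\eta$ be as in Proposition \ref{P:improve}. If $q\in\cP_k$ solves \eqref{neu} and $\|q\|\le K$, then $S=2X_1q/x_1$ belongs to $\cP_{k-2}$, and $\|(q,S)\|+1\le K'$ for a constant $K'$. Starting from $z_0$, we construct formal solutions $z_n=(P_n,R_n)$ such that, with $r=\rho^n$,
\begin{gather}
u\text{ is }\ep_kr^{k+1/2}\text{-close to }P_n\text{ in }B_r,\label{ind1}\\
\|z_{n+1}^r-z_n^r\|\le K'\ep_kr^{k-1/2}.\label{ind2}
\end{gather}
Suppose that $z_0,\dots,z_n$ have been found. By \eqref{ind2} we have $\|z_{i+1}-z_i\|\le K'\ep_k\rho^{i/2}$ for $i<n$. Thus both $z_n$ and $z=z_n^r=(P,R)$ lie within $C\ep_k$ of $z_0$, where $C$ does not depend on $n$ or $\ep_k$. Put $\ep=\ep_kr^{k-1/2}$. Applying \eqref{resid} to $z_n$ and rescaling, we find in $B_1$
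\[
|\Lp P|\le C\ep_k^2r^k\le C\ep_k\ep,\qquad\big||XP|^2-1\big|\le C\ep_k(\ep+|P|).
\]
If $\ep_k$ is small, the pair $(u_{e,r},P)$ is therefore $(\ep,\eta)$-flat. Let $q$ be given by Proposition \ref{P:improve}. As $(q,S)$ lies in the kernel of \eqref{diff} and $\Phi(z)=0$, we have
\[
\|\Phi(z+\ep(q,S))\|\le C\ep_k\ep.
\]
By Lemma \ref{L:formal} there is a formal solution $z'=(P',R')$ within $C\ep_k\ep$ of $z+\ep(q,S)$. For $\ep_k$ small, $\|z'-z\|\le K'\ep$ and $u_{e,r}$ is $\ep\rho^{k+1/2}$-close to $P'$ in $B_\rho$. We complete the induction by setting $z_{n+1}=(z')^{1/r}$.

By \eqref{ind2} the coefficients of degree $j\le k$ of $P_{n+1}-P_n$ are at most $K'\ep_k\rho^{n(k+1/2-j)}$. Hence $P_n$ converges to a polynomial $P$, and $|P-P_n|\le C\rho^{n(k+1/2)}$ in $B_{\rho^n}$. Every formal solution has $|XP_n(e)|=1$. Together with \eqref{ind1}, this proves (i).

(ii) Adding a constant, we may assume that $u(e)=3$. Then $u$ is a positive viscosity solution with empty free boundary. We repeat the argument for the pairs $(u,3+P)$, with $P(e)=0$. The last inequality of Definition \ref{D:adm} now follows from the smallness of $XP-e_1$, because $3+P\ge1$. We can thus discard $R$ and the second component of $\Phi$. The differential of the first component is still onto.

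In the proof of Proposition \ref{P:improve} the limit $v$ is now defined in all of $B_{1/2}$, vanishes at $e$, and solves $Lv=0$ in the viscosity sense. Continuous viscosity solutions of a linear degenerate elliptic equation with smooth coefficients are distributional solutions, see \cite{I}. By hypoellipticity $v$ is smooth, with interior estimates. Thus $q=T_kv$, which satisfies $Lq=0$, takes the place of the polynomial of Proposition \ref{P:neu}. The induction is unchanged, and the limit $P$ lies within $C\ep_k$ of $x_1$.
\end{proof}

Expansions of every order in the homogeneous sense imply smoothness in the Euclidean sense.

\begin{lemma}\label{L:whitney}
Let $E\subset\overline B_1$ be compact. For $g\in E$ and $k\ge1$ let $P_{g,k}\in\cP_k$, with $\|P_{g,k}\|\le C_k$. Suppose that, whenever $k\le k'$, $g,g'\in E$ and $d(g,g')\le r\le r_{k'}$, one has
\[
|P_{g,k}-P_{g',k'}|\le C_{k'}r^{k+1/2}
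\]
on some ball of radius $r/4$ contained in $B(g,r)$. Then there is $U\in C^\infty(\bG)$ with $|U-P_{g,k}|\le C_k'd(\cdot,g)^{k+1/2}$ in $B_2$, for all $g\in E$ and all $k$. The derivatives of $U$ on $E$ are bounded in terms of the $C_k$.
\end{lemma}

\begin{proof}
All norms on $\cP_{k'}$ are equivalent. Moreover, on $B_2$ a Euclidean derivative $\p^\alpha$ is a combination, with bounded coefficients, of products of at most $\kappa|\alpha|$ of the $X_i$. After translating and dilating we thus obtain
\begin{equation}\label{jets}
|\p^\alpha(P_{g,k}-P_{g',k'})|\le Cr^{k+1/2-\kappa|\alpha|}\quad\text{in }B(g,r).
\end{equation}
For $r_{k'}<r\le3$ this is trivially true. Taking $g'=g$ and $r\to0$, we see that $f_\alpha(g)=\p^\alpha P_{g,k}(g)$ does not depend on $k\ge\kappa|\alpha|$. Given $n$, take $k=k'\ge\kappa(|\alpha|+n)$ and $r=d(g,g')$. By \eqref{jets}, \eqref{dist} and the Taylor expansion of $\p^\alpha P_{g',k}$ at $g'$,
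\[
f_\alpha(g)=\sum_{|\beta|<n}f_{\alpha+\beta}(g')\frac{(g-g')^\beta}{\beta!}+O(|g-g'|^n).
\]
These are the hypotheses of Whitney's extension theorem \cite{Wh}, which gives a $C^\infty$ function $U$ with $\p^\alpha U=f_\alpha$ on $E$. Then $U-P_{g,\kappa k}=O(|\cdot-g|^{k+1})$, and \eqref{dist}, \eqref{jets} give the stated estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:flat}]
Let $\ep_0=\ep_1/8$ and $E=F(u)\cap\overline B_{3/4}$. For $g\in E$ we have $|\ell_\nu(g)|\le\ep_0$, so $u_{g,1/4}$ is $\ep_1$-close to $\ell_\nu$ in $B_1$. By Proposition \ref{P:expand}(i) with $k=1$, there is a unit vector $\nu(g)$ such that
\begin{equation}\label{c1}
u_{g,r}\text{ is }Cr^{1/2}\text{-close to }\ell_{\nu(g)}\text{ in }B_1,\qquad0<r\le\tfrac14.
\end{equation}
For every $k$ the same proposition therefore applies at a small radius depending only on $k$. We obtain polynomials $P_{g,k}\in\cP_k$, bounded uniformly in $g$, such that $u$ is $C_kr^{k+1/2}$-close to $P_{g,k}$ in $B(g,r)$ for $r\le r_k$. By \eqref{c1}, for small $r$ the ball $B(g,r)$ contains a ball of radius $r/4$ on which $u>0$. Where $u>0$, closeness is the usual two-sided estimate for $u-P_{g,k}$. Hence Lemma \ref{L:whitney} applies. It gives $U\in C^\infty(\bG)$ with $U=0$ and $XU(g)=\nu(g)$ on $E$, and such that, for every $k$,
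\begin{equation}\label{inf}
|u-U|\le C_kd(\cdot,E)^k\quad\text{in }\Om(u)\cap B_{3/4}.
\end{equation}

Let $g_0\in F(u)\cap B_{1/2}$. The smooth hypersurface $\{U=0\}$ divides a small neighborhood of $g_0$ into two connected sets, $\{U>0\}$ and $\{U<0\}$, neither of which meets $F(u)$. By \eqref{c1} the first contains points where $u>0$, and the second points where $u=0$. Hence $\Om(u)=\{U>0\}$ and $F(u)=\{U=0\}$ near $g_0$.

It remains to prove that $u$ is smooth up to $F(u)$. First, let $f$ be any $p$-harmonic function in $B_1$ with $f(e)=0$ and $|f-\ell_\nu|\le\ep_0$. We repeat the above construction with $E=\overline B_{3/4}$, using part (ii) of Proposition \ref{P:expand}. After the step $k=1$ we divide by the length of the gradient of the linear approximation, which lies in $[\frac12,2]$. The resulting smooth function equals $f$ on $\overline B_{3/4}$. Thus $f$ is smooth in $B_{3/4}$, with universal bounds on its derivatives.

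Now let $g\in\Om(u)$ be close to $g_0$, and let $r=d(g,F(u))$. Then $B(g,r)\subset\Om(u)$. By \eqref{c1} at a nearest point of $F(u)$, the preceding paragraph applies to $f=u_{g,r}-u_{g,r}(e)$. So $u$ is smooth in $B(g,r/2)$, with $|\p^\alpha u|\le C_\alpha r^{-\kappa|\alpha|}$. This ball contains the Euclidean ball of radius $cr^\kappa$ around $g$. By \eqref{inf} and interpolation, for $0<t\le cr^\kappa$,
\[
|\p^\alpha(u-U)(g)|\le C_{\alpha,k}\big(t^{-|\alpha|}r^k+t\,r^{-\kappa(|\alpha|+1)}\big).
\]
We take $t$ to be a high power of $r$, and then $k$ large. It follows that all derivatives of $u-U$ tend to zero at $F(u)$. The function equal to $u$ in $\Om(u)$ and to $U$ elsewhere is thus $C^\infty$ near $g_0$, and its positive part is $u$.
\end{proof}

\section{Minimizers}\label{S:min}

We begin with the analogues of the basic estimates of \cite{AC}. For $p=2$ compare \cite{FV} and \cite{FFM}.

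\begin{lemma}\label{L:basic}
A minimizer $u$ in $D$ is locally H\"older continuous, with bounds depending only on its local supremum. If $B(g,2r)\subset D$, then
\begin{gather}
\sup_{B(g,r)}u\le C\Big(\inf_{B(g,r)}u+r\Big),\label{up}\\
\sup_{B(g,r)}u\ge cr\quad\text{if }g\in\overline{\Om(u)}.\label{low}
\end{gather}
Moreover, $|F(u)|=0$.
\end{lemma}

\begin{proof}
Let $\zeta$ be Lipschitz and compactly supported in $D$, with $0\le\zeta\le1$. Let $\lambda\in\R$ and $f=(u-\lambda)^\pm$. By convexity, on $\{f>0\}$ the competitor $v=u\mp\zeta^pf$ satisfies $|Xv|^p\le(1-\zeta^p)|Xu|^p+p^pf^p|X\zeta|^p$. Hence
\begin{equation}\label{cacc}
\int\zeta^p|Xf|^p\le p^p\int f^p|X\zeta|^p+(p-1)|\{f>0,\ \zeta>0\}|.
\end{equation}
For $f=u$ the positivity set shrinks, and we get more precisely
\begin{equation}\label{cacc2}
\int\zeta^p|Xu|^p+(p-1)|\{u>0,\ \zeta=1\}|\le p^p\int u^p|X\zeta|^p.
\end{equation}

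We remove the last term of \eqref{cacc} by the classical device of adding a variable. On the Carnot group $\bG\times\R$ let $\tilde u(g,y)=u(g)+y$ and $\tilde f=(\tilde u-\lambda)^\pm$. For a cut-off $\zeta$ we have $\int_{\{\tilde f>0\}}\zeta^p=\pm\int\zeta^p\p_y\tilde f$. Integration by parts and H\"older's inequality give
\[
\int_{\{\tilde f>0\}}\zeta^p\le p^p\int\tilde f^p|\p_y\zeta|^p.
\]
We combine this with \eqref{cacc}, used for each $y$ at the level $\lambda-y$ and with a smaller cut-off. For concentric balls $\tilde B_\rho\subset\tilde B_{\rho'}\Subset D\times\R$ we obtain
\[
\int_{\tilde B_\rho}|(X\tilde f,\p_y\tilde f)|^p\le\frac C{(\rho'-\rho)^p}\int_{\tilde B_{\rho'}}\tilde f^p.
\]
This says that $\pm\tilde u$ belong to the De Giorgi class. In a doubling metric space with a $(1,1)$-Poincar\'e inequality such functions are locally bounded and H\"older continuous, and the positive ones satisfy the scale invariant Harnack inequality, see \cite{KS}. Applying the latter to $\tilde u+2r$ along a chain of balls gives \eqref{up}.

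For \eqref{low} we may assume $g=e$ and $r=1$. Let $Y(\rho)=\int_{B_\rho}u^p$. The Sobolev inequality in \eqref{sob} implies $\int|f|^p\le C|\{f\ne0\}|^{p/Q}\int|Xf|^p$ for compactly supported $f$. We apply this to the product of $u$ and a cut-off, and estimate both factors by \eqref{cacc2}. The result is
\[
Y(\rho)\le C\big((\rho'-\rho)^{-p}Y(\rho')\big)^{1+p/Q},\qquad\tfrac12\le\rho<\rho'\le1.
\]
If $\sup_{B_1}u$ is small, iteration gives $Y(\frac12)=0$, and so $e\notin\overline{\Om(u)}$.

By \eqref{low} and \eqref{up}, every small ball centered on $F(u)$ contains a ball of comparable radius in which $u>0$. So $F(u)$ has no points of Lebesgue density.
\end{proof}

A minimizer is $p$-harmonic in every open set in which it is positive a.e., because there no competitor has a positivity set of larger measure. By the Harnack inequality it is then positive everywhere in that set. Comparison with $u-t\phi$, $\phi\ge0$, shows that
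\[
\int\phi\,d\mu=-\int\langle A(Xu),X\phi\rangle
\]
defines a nonnegative Radon measure $\mu$, which is carried by $F(u)$.

\begin{lemma}\label{L:comp}
Let $u_j$ be minimizers in open sets which eventually contain each compact subset of a connected open set $D$. Suppose that the $u_j$ are bounded at one point of $D$. Then a subsequence converges, locally uniformly and in $W^{1,p}_{H,loc}(D)$, to a minimizer $u$. Limits in $D$ of points of $F(u_j)$ belong to $F(u)$, and $\Om(u_j)\to\Om(u)$ in $L^1_{loc}(D)$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:basic} and \eqref{cacc2}, a subsequence converges locally uniformly and weakly in $W^{1,p}_{H,loc}$, and the measures $\mu_j$ are locally bounded. For $0\le\zeta\in C_0^\infty(D)$ we have
\[
\int\langle A(Xu_j),X(\zeta(u_j-u))\rangle=-\int\zeta(u_j-u)\,d\mu_j\to0.
\]
Hence $\int\zeta\langle A(Xu_j)-A(Xu),Xu_j-Xu\rangle\to0$, which gives the strong convergence.

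Let $v-u$ have compact support in $O\Subset D$, and let $\zeta\in C^\infty_0(O)$. Comparing $u_j$ with $v+(1-\zeta)(u_j-u)$, we find in the limit
\[
J(u,O)\le J(v,O)+(p-1)|O\cap\{\zeta\ne1\}|.
\]
The last term can be made arbitrarily small, so $u$ is a minimizer. The remaining assertions follow from \eqref{low} and $|F(u)|=0$.
\end{proof}

In particular, if $g\in F(u)$ and $r_j\to0$, a subsequence of $u_{g,r_j}$ converges to a minimizer $V$ in $\bG$ with $e\in F(V)$. We call $V$ a \emph{blow-up}. We do not know whether blow-ups are homogeneous, and the next lemma allows us to do without this information.

\begin{lemma}\label{L:rigid}
Let $V\not\equiv0$ be a minimizer in $\bG$, and let $\ell=\ell_\nu$. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $V=0$ on $\{\ell\le0\}$, and $\alpha=\sup_{\{\ell>0\}}V/\ell$;
\item[(b)] $\alpha=\inf_{\{\ell>0\}}V/\ell$ is positive.
\end{itemize}
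Then $\alpha=1$, and $\ell^+$ is a locally uniform limit of rescalings of $V$.
\end{lemma}

\begin{proof}
We take $\ell=s$. In both cases $0<\alpha<\infty$, where in (a) we use \eqref{up}. Choose points $w_j\exp(r_jX_1)$, $r_j>0$, along which $V/s$ tends to $\alpha$. By Lemma \ref{L:comp} a subsequence of $V_{w_j,r_j}$ converges to a minimizer $V'$. In $\bG^+$ the function $V'-\alpha s$ has one sign, and it vanishes at $\exp X_1$. Near each of its zeros in $\bG^+$ the function $V'$ is positive, hence $p$-harmonic. By the strong comparison principle of Section \ref{S:pharm} the set of these zeros is open. Thus $V'=\alpha s$ in $\{s\ge0\}$.

In case (a) we clearly have $V'=\alpha s^+$. The same is true in case (b). Otherwise $\alpha'=\sup_{\{s<0\}}V'/|s|$ would be positive, and finite by \eqref{up}. Repeating the construction in $\{s<0\}$ would then produce the minimizer $\alpha s^++\alpha's^-$. This function is positive a.e. but not everywhere, which is impossible.

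Finally, for $\phi\in C_0^\infty(O)$, the derivative of $J(\alpha(s+t\phi)^+,O)$ at $t=0$ is
\[
p\alpha^p\int_{\bG^+}\p_s\phi\,dg+(\alpha^p+p-1)\int_\bW\phi\,dw=(p-1)(1-\alpha^p)\int_\bW\phi\,dw.
\]
It must vanish, and so $\alpha=1$.
\end{proof}

\section{Proof of Theorems \ref{T:min} and \ref{T:sing}}\label{S:final}

\begin{proof}[Proof of Theorem \ref{T:min}]
Let $g$ and $\phi$ be as in Definition \ref{D:visc}, and write $X\phi(g)=\alpha\nu$ with $\alpha>0$ and $|\nu|=1$. Let $V$ be a blow-up at $g$. If $\phi\le u$ near $g$, then $V\ge\alpha\ell_\nu$, and Lemma \ref{L:rigid}(b) gives $\alpha\le1$. If $u\le\phi^+$, then $V\le\alpha\ell_\nu^+$, and Lemma \ref{L:rigid}(a) gives $\alpha\ge1$. Thus $u$ is a viscosity solution.

Next, suppose that a minimizer $f$ satisfies $|f-\ell_\nu^+|\le\tau$ in $B_2$, with $\tau$ small. By \eqref{low} it vanishes in $B_1\cap\{\ell_\nu\le-C\tau\}$, and so it is $(C+1)\tau$-close to $\ell_\nu$ in $B_1$. By Theorem \ref{T:flat} we can fix $\tau_0>0$ such that
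\begin{equation}\label{reg}
\sup_{B_2}|f-\ell_\nu^+|<\tau_0\quad\Longrightarrow\quad\Sigma(f)\cap B_{1/2}=\varnothing,\quad F(f)\cap B_{1/4}\ne\varnothing.
\end{equation}

To prove (i) it suffices, by the usual comparison of a measure with Hausdorff measure, to show that
\begin{equation}\label{ahl}
cr^{Q-1}\le\mu(B(g,r))\le Cr^{Q-1},\qquad g\in F(u),\quad B(g,8r)\subset D.
\end{equation}
We may take $g=e$ and $r=1$. The upper bound follows from \eqref{up} and \eqref{cacc2}. If the lower bound failed, Lemma \ref{L:comp} would produce a minimizer which is $p$-harmonic in $B_1$ and has $e$ on its free boundary. This contradicts the Harnack inequality.

To prove (iii), let $V$ be a blow-up along a subsequence of the $r_j$. By Lemma \ref{L:comp}, $\Om(V)$ agrees a.e. with $\{\ell_\nu>0\}$. Thus $V$ is positive and $p$-harmonic in this half-space, and vanishes outside it. By \eqref{low} and the Harnack inequality, $V\ge c\ell_\nu$. Both cases of Lemma \ref{L:rigid} now apply, and they give $V=\ell_\nu^+$. By \eqref{reg} the point $g$ is regular.

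We turn to (ii). We claim that there is $c_0\in(0,\frac12)$ such that, for every minimizer $u$ in $B_1$ with $e\in F(u)$,
\begin{equation}\label{por}
B(g',c_0)\cap\Sigma(u)=\varnothing\quad\text{for some }g'\in F(u)\cap B_{1/2}.
\end{equation}
Suppose that this fails for minimizers $u_j$ with $c_0=1/j$, and let $u$ be a limit as in Lemma \ref{L:comp}. Then $e\in F(u)$. The set $E=\overline{\Om(u)}\cap B_{1/4}$ is nonempty and relatively closed. It is not all of $B_{1/4}$, for otherwise $u$ would be positive a.e., hence everywhere, in this ball.

We look for a ball tangent to $E$ at a non-characteristic point. By a theorem of Bony \cite{B}, if a smooth vector field is tangent to every Euclidean ball in $B_{1/4}\setminus E$ at the points where that ball touches $E$, then its integral curves in $B_{1/4}$ which meet $E$ stay in $E$. This cannot hold for all the $X_i$, since by Chow's theorem their integral curves connect any two points of $B_{1/4}$. Hence some Euclidean ball $\{\phi<0\}\subset B_{1/4}\setminus E$, with $\phi=|\cdot-g_*|^2-R^2$, touches $E$ at a point $g_0\in F(u)$ where $X\phi(g_0)\ne0$.

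Let $\nu=X\phi(g_0)/|X\phi(g_0)|$. Every blow-up $V$ at $g_0$ vanishes on $\{\ell_\nu\le0\}$. By Lemma \ref{L:rigid}(a), $\ell_\nu^+$ is a limit of rescalings of $V$. It is therefore a limit of rescalings $u_{g,r}$ with $g\to g_0$ and $r\to0$. Fix $g$ and $r$ such that $B(g,2r)\subset B_{1/2}$ and $u_{g,r}$ satisfies the hypothesis of \eqref{reg}. So does $(u_j)_{g,r}$ for large $j$. Then $u_j$ satisfies \eqref{por} with $c_0=r/4$. This contradiction proves the claim.

We return to the given minimizer. Let $\Sigma_0\subset\Sigma(u)$ be compact, and put $\mathcal M(r)=\mu(\{d(\cdot,\Sigma_0)<r\})$. For small $r$ choose a maximal $2r$-separated subset $\{g_i\}$ of $\Sigma_0$, with $n(r)$ elements. By \eqref{ahl}, $\mathcal M(r)$ is comparable to $n(r)r^{Q-1}$. By \eqref{por}, each of the disjoint balls $B(g_i,r)$ contains a ball of radius $c_0r/2$, centered on $F(u)$, whose distance from $\Sigma_0$ is at least $c_0r/2$. Using \eqref{ahl} again, we find
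\[
\mathcal M(r)-\mathcal M(c_0r/2)\ge c_1\mathcal M(r),\qquad c_1=c_1(\bG,p)\in(0,1).
\]
Iteration gives $\mathcal M(r)=O(r^\vartheta)$ with $\vartheta=\vartheta(\bG,p)\in(0,1)$. Hence $n(r)=O(r^{-(Q-1-\vartheta)})$, and (ii) follows.
\end{proof}

The last proof rests on the familiar fact that characteristic points can be forced by topology.

\begin{proof}[Proof of Theorem \ref{T:sing}]
Let $K=\overline B_1$. We minimize $J(\cdot,\bG)$ among the $v\in W_H^{1,p}(\bG)$ with $v\ge1$ a.e. on $K$. By truncation we may restrict to $0\le v\le1$, and then $\int v^p\le|\{v>0\}|$. The direct method gives a solution $u$ with $0\le u\le1$, which is a minimizer in $\bG\setminus K$. We set $u=1$ on $K$. By \eqref{low} the set $\Om=\{u>0\}$ is bounded.

We first show that $\Om$ contains a neighborhood of $K$. Competitors which lie above $u$ are admissible, so \eqref{cacc} holds for $(\lambda-u)^+$ and all cut-offs in $\bG$. Let $g\in K$ and $0<r\le1$. The function $f(h)=u(g\,\delta_rh)$ then satisfies \eqref{dg} for $\lambda\ge r$, with $a=b=p$ and a constant depending only on $p$. Since $d$ is geodesic, $K\cap B(g,r)$ contains a ball of radius $r/2$. Lemma \ref{L:dg} thus applies with $\sigma=|B_{1/2}|$ and $r=\lambda_0$, and it gives $u\ge\lambda_0$ in $B(g,\lambda_0)$. Consequently $\Om$ is open and $\p\Om=F(u)$.

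Next, we show that $\overline\Om$ is starshaped. For $t>1$ the function $u_t=u\circ\delta_t$ minimizes
\[
J_t(v)=\int_\bG|Xv|^p+t^p(p-1)|\{v>0\}|
\]
among the functions which are at least one on $\delta_{1/t}K\subset K$. We add the inequalities
\[
J_1(u)\le J_1(\max\{u,u_t\}),\qquad J_t(u_t)\le J_t(\min\{u,u_t\}).
\]
The gradient terms cancel, and we are left with $(t^p-1)|\{u_t>0\}\setminus\Om|\le0$. So the open set $\delta_{1/t}\Om$ lies in $\overline\Om$ for every $t>1$. The dilations therefore contract $\overline\Om$ to $e$ within itself, and its Euler characteristic is one.

Suppose now that $\Sigma(u)=\varnothing$. Then $\overline\Om$ is a compact smooth manifold with boundary. The horizontal field $-\sum(X_iu)X_i$ is smooth near $\p\Om$ and points strictly outward there. Multiplying it by a smooth function supported near $\p\Om$, we obtain a smooth horizontal field $Z$ on $\overline\Om$ with the same boundary values. Since $\bG$ is not Abelian, there is a nonzero left-invariant field $Y\in V_2$. For small $\tau>0$ the field $Z+\tau Y$ still points outward, and it has no zeros because $Y$ is nowhere horizontal. By the Poincar\'e--Hopf theorem the Euler characteristic of $\overline\Om$ is zero. This contradiction completes the proof.
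\end{proof}

\begin{thebibliography}{BGM}

\bibitem[AC]{AC} H. W. Alt and L. A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. \textbf{325} (1981), 105--144.

\bibitem[BGM]{BGM} A. Banerjee, N. Garofalo and I. H. Munive, \emph{Compactness methods for $\Gamma^{1,\alpha}$ boundary Schauder estimates in Carnot groups}, Calc. Var. Partial Differential Equations \textbf{58} (2019).

\bibitem[BLU]{BLU} A. Bonfiglioli, E. Lanconelli and F. Uguzzoni, \emph{Stratified Lie groups and potential theory for their sub-Laplacians}, Springer, 2007.

\bibitem[B]{B} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969), 277--304.

\bibitem[C]{C} L. A. Caffarelli, \emph{A Harnack inequality approach to the regularity of free boundaries, II}, Comm. Pure Appl. Math. \textbf{42} (1989), 55--78.

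\bibitem[CJK]{CJK} L. A. Caffarelli, D. Jerison and C. E. Kenig, \emph{Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. \textbf{350} (2004), 83--97.

\bibitem[CDG]{CDG} L. Capogna, D. Danielli and N. Garofalo, \emph{An embedding theorem and the Harnack inequality for nonlinear subelliptic equations}, Comm. Partial Differential Equations \textbf{18} (1993), 1765--1794.

\bibitem[DGP]{DGP} D. Danielli, N. Garofalo and A. Petrosyan, \emph{The sub-elliptic obstacle problem: $C^{1,\alpha}$ regularity of the free boundary in Carnot groups of step two}, Adv. Math. \textbf{211} (2007), 485--516.

\bibitem[DP]{DP} D. Danielli and A. Petrosyan, \emph{A minimum problem with free boundary for a degenerate quasilinear operator}, Calc. Var. Partial Differential Equations \textbf{23} (2005), 97--124.

\bibitem[DS]{DS} D. De Silva, \emph{Free boundary regularity for a problem with right hand side}, Interfaces Free Bound. \textbf{13} (2011), 223--238.

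\bibitem[DFS]{DFS} D. De Silva, F. Ferrari and S. Salsa, \emph{Regularity of higher order in two-phase free boundary problems}, Trans. Amer. Math. Soc. \textbf{371} (2019), 3691--3720.

\bibitem[DJ]{DJ} D. De Silva and D. Jerison, \emph{A singular energy minimizing free boundary}, J. Reine Angew. Math. \textbf{635} (2009), 1--21.

\bibitem[DF]{DF} A. Dzhugan and F. Ferrari, \emph{Domain variation solutions for degenerate two phase free boundary problems}, Math. Eng. \textbf{3} (2021).

\bibitem[FF]{FF} F. Ferrari and N. Forcillo, \emph{A counterexample to the monotone increasing behavior of an Alt--Caffarelli--Friedman formula in the Heisenberg group}, Rend. Lincei Mat. Appl. \textbf{34} (2023).

\bibitem[FFM]{FFM} F. Ferrari, N. Forcillo and E. M. Merlino, \emph{Regularity for almost minimizers of a one-phase Bernoulli-type functional in Carnot groups of step two}, Calc. Var. Partial Differential Equations \textbf{64} (2025).

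\bibitem[FV]{FV} F. Ferrari and E. Valdinoci, \emph{Density estimates for a fluid jet model in the Heisenberg group}, J. Math. Anal. Appl. \textbf{382} (2011), 448--468.

\bibitem[GN]{GN} N. Garofalo and D.-M. Nhieu, \emph{Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces}, Comm. Pure Appl. Math. \textbf{49} (1996), 1081--1144.

\bibitem[GP]{GP} N. Garofalo and N. C. Phuc, \emph{Boundary behavior of $p$-harmonic functions in the Heisenberg group}, Math. Ann. \textbf{351} (2011), 587--632.

\bibitem[Gi]{Gi} E. Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem[H]{H} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. \textbf{119} (1967), 147--171.

\bibitem[I]{I} H. Ishii, \emph{On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac. \textbf{38} (1995), 101--120.

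\bibitem[J]{J} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. \textbf{53} (1986), 503--523.

\bibitem[JS]{JS} D. Jerison and O. Savin, \emph{Some remarks on stability of cones for the one-phase free boundary problem}, Geom. Funct. Anal. \textbf{25} (2015), 1240--1257.

\bibitem[KN]{KN} D. Kinderlehrer and L. Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{4} (1977), 373--391.

\bibitem[KS]{KS} J. Kinnunen and N. Shanmugalingam, \emph{Regularity of quasi-minimizers on metric spaces}, Manuscripta Math. \textbf{105} (2001), 401--423.

\bibitem[KoN]{KoN} J. J. Kohn and L. Nirenberg, \emph{Non-coercive boundary value problems}, Comm. Pure Appl. Math. \textbf{18} (1965), 443--492.

\bibitem[LZ]{LZ} Y. Lian and K. Zhang, \emph{Boundary pointwise regularity and applications to the regularity of free boundaries}, Calc. Var. Partial Differential Equations \textbf{62} (2023).

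\bibitem[S]{S} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

\bibitem[W]{W} G. S. Weiss, \emph{Partial regularity for a minimum problem with free boundary}, J. Geom. Anal. \textbf{9} (1999), 317--326.

\bibitem[Wh]{Wh} H. Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. \textbf{36} (1934), 63--89.

\end{thebibliography}

\end{document}
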